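\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\Fl}{\mathsf F}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{The singularity probability of random $d$-regular graphs\\ of fixed degree}
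\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $d\geq3$. We prove that the adjacency matrix $A$ of a random $d$-regular directed graph on $n$ vertices satisfies
\[
\bP(A\text{ is singular in }\bR)=(1+o(1))\,d!\,(1-1/d)^d\,n^{2-d},
\]
and that singularity is almost always caused by two equal rows or two equal columns. This confirms a prediction of Nguyen and Pan, whose bound $n^{-1/3+o(1)}$ was the best known. For undirected graphs we show that the probability is $(8/9+o(1))/n$ if $d=3$ and at most $n^{-d/2+o(1)}$ if $d\geq 4$. The latter exponent is optimal for $d=4$. The proofs count null vectors modulo prime powers that are larger than $n$.
\end{abstract}

\section{Introduction}

How likely is a discrete random matrix to be singular? For an $n\times n$ matrix of independent uniform signs, Koml\'os \cite{Kom} showed that the probability tends to zero, Kahn, Koml\'os and Szemer\'edi \cite{KKS} that it is exponentially small, and Tikhomirov \cite{Tik} that it equals $(1/2+o(1))^n$. One expects singularity to come almost always from the simplest obstruction, a repeated row or column up to sign. For independent entries this was recently established by Hu, Song and Wu \cite{HSW}. For symmetric sign matrices see \cite{CTV,CJMS,OAI}.

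The same question for adjacency matrices of random $d$-regular graphs has to cope with dependent entries. Directed graphs of growing degree were treated by Cook \cite{Cook} and by Litvak, Lytova, Tikhomirov, Tomczak-Jaegermann and Youssef \cite{LLTTY}. Exponential bounds are known for dense graphs \cite{JSS,SWYY}.

For fixed $d\geq3$, asymptotic nonsingularity was proved by Huang \cite{Huang}, and by M\'esz\'aros \cite{Mes} and Nguyen and Wood \cite{NW}. Shifted matrices were studied by He and Huang \cite{HH}. Huang bounded the singularity probability by $n^{-\mathfrak d}$, with $\mathfrak d=\min\{1/4,(d-2)/2d\}$ for directed graphs and $\mathfrak d=\min\{1/8,(d-2)/(5d-6)\}$ for undirected graphs. He also noted a lower bound of order $n^{2-d}$. Nguyen and Pan \cite{NP} improved the directed bound to $n^{-1/3+o(1)}$. They predicted that $n^{2-d}$ is the true order, with identical rows or columns as the main cause. To our knowledge these are the best previous bounds. In this paper we prove the prediction for every $d\geq3$, and its undirected analogue for $d=3$. For undirected graphs with $d\geq4$ we obtain the exponent $d/2$.

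Our starting point is the idea of \cite{Huang} to count null vectors over a finite ring. A modulus $q$ cannot give a better bound than $1/q$, so we need $q\gg n^{d-2}$. Most residues then do not occur among the coordinates of a vector, and the local central limit theorems of \cite{Huang,NP} are not available. For directed graphs we take $q=p^k$ and increase $k$ one step at a time. Equidistribution of right null vectors modulo $p^{k-1}$ gives a crude estimate modulo $p^k$. Resampling some of the rows then converts this into equidistribution of left null vectors modulo $p^k$. For undirected graphs rows cannot be resampled separately from columns. There we use the congruence $v^tAv\equiv0\pmod{p^2}$, which makes sense for a null vector $v$ modulo $p$, and we bound the resulting exponential sums by operator norms.

\subsection{Main results}

We use the configuration model \cite{Bol}. Write $[n]=\{1,\dots,n\}$ and give each vertex $i$ the $d$ points $\{i\}\times[d]$.
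\begin{enumerate}
\item In the directed model, $\pi$ is a uniformly random bijection from one copy of $[n]\times[d]$, the row points, to another, the column points. The entry $A_{ij}$ is the number of points of row $i$ sent to points of column $j$. We view $\pi$ as a bipartite multigraph between rows and columns.
\item In the undirected model, $dn$ is even and the points are paired uniformly at random. The entry $A_{ij}$ is the number of edges between $i$ and $j$, where a loop counts twice.
\end{enumerate}
In both models all row and column sums equal $d$. The event that there are no loops or multiple edges has probability bounded away from zero. Conditioning on it gives the \emph{uniform model} of simple directed or undirected $d$-regular graphs \cite{Bol,Wor}. We say that $A$ has \emph{twins} if two of its rows, or two of its columns, are equal.

\begin{theorem}\label{t:mod}
Fix $d\geq3$ and $\eps>0$, and let $n$ be large. In the directed configuration model there is a prime power $q=p^k\geq n^{d-1-\eps}$ such that
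\begin{equation}\label{e:dir}
\bP\big(A\text{ has no twins, and }Av\equiv0\ (\mathrm{mod}\ q)\text{ for some }v\not\equiv0\ (\mathrm{mod}\ p)\big)=O(1/q).
\end{equation}
In the undirected configuration model there is a prime $p$ with $p^2\geq n^{d/2-\eps}$ such that
\begin{equation}\label{e:und}
\bP\left(\begin{array}{c}A\text{ has no twins, and for some }v\not\equiv0\ (\mathrm{mod}\ p)\\ Av\equiv0\ (\mathrm{mod}\ p)\text{ and }v^tAv\equiv0\ (\mathrm{mod}\ p^2)\end{array}\right)=O(1/p^2).
\end{equation}
\end{theorem}

A singular integer matrix has a null vector with coprime integer coordinates, and this vector satisfies all the congruences above. Passing to the uniform model costs only a constant factor. This gives the following.

\begin{theorem}\label{t:notwins}
Fix $d\geq3$ and $\eps>0$. In the configuration model and in the uniform model, for $n$ large,
\[
\bP(A\text{ is singular in $\bR$ and has no twins})\leq
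\begin{cases}n^{1-d+\eps}&\text{for directed graphs},\\ n^{-d/2+\eps}&\text{for undirected graphs}.\end{cases}
\]
\end{theorem}

The probability of twins is computed in Proposition \ref{p:twins}. Adding it, we arrive at our main result.

\begin{theorem}\label{t:main}
Fix $d\geq3$, and consider the configuration model or the uniform model. For directed graphs,
\[
\bP(A\text{ is singular in }\bR)=(1+o(1))\,d!\,(1-1/d)^d\,n^{2-d}.
\]
For undirected graphs this probability is $(8/9+o(1))/n$ if $d=3$, is $n^{-2+o(1)}$ if $d=4$, and is at most $n^{-d/2+o(1)}$ if $d\geq5$.
\end{theorem}

\begin{remark}
We expect twins to dominate for undirected graphs of every degree $d\geq 3$, but we prove this only for $d=3$. For $d\geq5$ a gap remains between the exponents $d/2$ and $d-2$.
\end{remark}

Throughout, $n$ is large, and constants may depend on $d$ and $\eps$. An event holds \emph{with overwhelming probability} if it fails with probability $O(n^{-C})$ for every $C$. We write $\bZ_q=\bZ/q\bZ$ and $e_q(x)=\exp(2\pi\mathrm ix/q)$.

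\section{Sparse Null Vectors}

In this section we deal with the local causes of singularity. The support of a null vector over $\bF_p$ is a \emph{stopping set}: no row is joined to it by exactly one edge. In the undirected model we impose this condition only at the vertices outside the set.

\begin{proposition}\label{p:sparse}
There is $\gamma=\gamma(d)>0$ with the following property. Let $p>d$ be prime. In either configuration model, with probability $1-O(n^{1-d})$, either $A$ has twins or every nonzero null vector of $A$ over $\bF_p$ has at least $\gamma n$ nonzero coordinates.
\end{proposition}

\begin{proof}
Fix a set $S$ of size $s\leq\gamma n$, and expose the partners of its points one at a time. Call a step a collision if it reaches a row that was reached before or, in the undirected model, a vertex of $S$. Each step is a collision with conditional probability $O(s/n)$, and a stopping set needs at least $ds/2$ collisions. So the expected number of stopping sets of size $s$ is at most
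\begin{equation}\label{e:stop}
\binom ns2^{ds}(Cs/n)^{\lceil ds/2\rceil}\leq\big(C'(s/n)^{d/2-1}\big)^s .
\end{equation}
For $s=3$ the left side is $O(n^{1-d})$. If $\gamma$ is small, the right side sums to $O(n^{4-2d})=O(n^{1-d})$ over $4\leq s\leq\gamma n$. No column vanishes modulo $p$, since $p>d$. If a nontrivial combination of two columns vanishes modulo $p$, then the column sums show that its coefficients are opposite. The two columns are then congruent, and hence equal.
\end{proof}

We also need a relative version in the directed model. Let $T$ be a set of rows, $J$ a set of columns, and $N(J)$ the set of rows adjacent to $J$. A set $S$ of columns is \emph{$(T,J)$-stopping} if $S\cap J=\emptyset$ and no row outside $T\cup N(J)$ is joined to $S$ by exactly one edge. We decrease $\gamma$ if necessary, so that the next statement also holds.

\begin{proposition}\label{p:rel}
Let $0<\eps<1/4$ and $|T|+d|J|\leq2n^{1-\eps}$. With overwhelming probability, the union of all $(T,J)$-stopping sets of size less than $\gamma n$ has size at most $n^{1-2\eps}$.
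\end{proposition}

\begin{proof}
Condition on the edges at $J$. Expose the edges at a set $S$ disjoint from $J$, of size $s\in[n^{1-2\eps},\gamma n]$. A step lands in $T\cup N(J)$ with conditional probability $O(n^{-\eps})=O(\sqrt{s/n})$. If $S$ is $(T,J)$-stopping and $a$ steps land there, then at least $(ds-a)/2$ of the other steps are collisions. So $S$ is $(T,J)$-stopping with probability at most $(Cs/n)^{ds/2}$. As in \eqref{e:stop}, with overwhelming probability no such set has size in $[n^{1-2\eps},\gamma n]$. The claim follows, because a union of two $(T,J)$-stopping sets is $(T,J)$-stopping.
\end{proof}

\begin{proposition}\label{p:twins}
Put $c_d=d!(1-1/d)^d$. In the directed configuration and uniform models, twins have probability $(1+o(1))c_dn^{2-d}$. In the undirected models they have probability of order $n^{2-d}$, and this probability is $(1+o(1))c_3/(2n)$ if $d=3$.
\end{proposition}

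\begin{proof}
In a configuration model, a fixed multigraph with $x$ vertices and $h$ edges has $O(n^{x-h})$ copies on average. A pair of twins with its incident edges has $x-h\leq2-d$. Equality holds only for $K_{2,d}$ and, in the undirected model with $d\geq4$, for certain adjacent twins that carry loops. Two given rows form the small side of a $K_{2,d}$ with probability
\[
(1+o(1))\binom nd(d!)^2(d(d-1))^d(dn)^{-2d}=(1+o(1))c_dn^{-d}.
\]
There are $2\binom n2$ pairs of rows or columns in the directed model, and $\binom n2$ pairs in the undirected one. Every proper subgraph of $K_{2,d}$ has $h-x\leq d-3$, so the union of two distinct copies has $x-h\leq1-d$. The Bonferroni inequalities now give the claim for the configuration models.

Conditioning on one simple copy of $K_{2,d}$ changes only boundedly many degrees. It therefore does not change the Poisson limit of the number of loops and double edges \cite{Bol,Wor}, and the same asymptotics hold in the uniform models.
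\end{proof}

\section{Proof of Theorem \ref{t:mod} for Directed Graphs}

Fix $0<\eps<1/(10d)$, and put
\[
k_0=\lceil4d/\eps\rceil,\qquad \alpha=\frac{\eps}{10k_0},\qquad k_1=\Big\lfloor\frac{d-1-d\eps}{\alpha}\Big\rfloor,\qquad t_m=\big\lfloor n^{1-\eps}(\log n)^{-m}\big\rfloor .
\]
Choose a prime $p\in[n^\alpha/2,n^\alpha]$, and let $q_0=p^{k_0}\leq n^{\eps/10}$. We prove \eqref{e:dir} for $q=p^{k_1}$, which lies between $n^{d-1-(d+1)\eps}$ and $n^{d-1-d\eps}$. This suffices, as $\eps$ is arbitrary. All indices $k$ and $m$ below are bounded.

Let $q=p^k$. A vector $v\in\bZ_q^n$ is \emph{spread} if at least $\gamma n$ of its coordinates are nonzero modulo $p$. Put $v^\pi(i,a)=v_j$ if $\pi(i,a)$ is a point of column $j$, so that $(Av)_i=\sum_av^\pi(i,a)$. Write $v^\pi_T$ for the restriction of this array to $T\times[d]$. For $t=t_m$, $T=[t]$, $b\in\bZ_q^n$ and $y\in\bZ_q^{T\times[d]}$, define
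\[
N_q(b,y)=\#\{v\in\bZ_q^n\text{ spread}:\ (Av)_i=b_i\text{ for }i\notin T,\ v^\pi_T=y\}.
\]
The following equidistribution property drives the proof.

\begin{quote}
$\Fl(q,t)$: there is an event $\cG$ of overwhelming probability such that, uniformly over all $y$ and all $b$ with $|\supp b|\leq t$,
\[
\bE[\one_{\cG}N_q(b,y)]\leq n^{o(t)}q^{-(d-1)t}.
\]
\end{quote}

In Section \ref{s:small} we prove this for $q\leq q_0$. Sections \ref{s:second} and \ref{s:resample} prepare the induction to larger moduli, which we carry out in Section \ref{s:induct}. Since $\pi^{-1}$ is also uniform, every statement about $A$ applies to $A^t$ as well.

\subsection{Small modulus estimate}\label{s:small}

The counting in this subsection is a version of the large deviation estimate of \cite{Huang}.

\begin{proposition}\label{p:small}
Let $q=p^k$ with $1\leq k\leq k_0$.
\begin{enumerate}
\item[(i)] With overwhelming probability, $A$ has at most $\exp(n^\eps)$ null vectors over $\bF_p$.
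\item[(ii)] With overwhelming probability, every spread $v\in\bZ_q^n$ with $|\supp Av|\leq2t_0$ takes each value at most $2n/q$ times.
\item[(iii)] $\Fl(q,t_m)$ holds for every $m\geq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a probability measure $\mu$ on $\bZ_q$ and $z\in\bZ_q$, put
\[
\Theta_\mu(z)=\sum_{x_1+\dots+x_d=z}\ \prod_{a=1}^d\mu(x_a)^{1-1/d}=\sum_{x_1+\dots+x_d=z}\ \prod_{a=1}^dP_a(x)^{1/d}.
\]
Here $P_a$ is the law on the solutions under which the coordinates other than $x_a$ are independent with law $\mu$. By H\"older's inequality,
\[
\Theta_\mu(z)\leq\Big(\sum_x\sqrt{P_1(x)P_d(x)}\Big)^{2/d}\leq\big(1-d_{\rm TV}(P_1,P_d)^2\big)^{1/d}\leq1.
\]
Let $\hat\mu(\xi)=\sum_x\mu(x)e_q(\xi x)$. For $z=0$, the mean of $e_q(\xi x_d)$ is $\hat\mu(\xi)$ under $P_1$ and $\hat\mu(-\xi)^{d-1}$ under $P_d$. Since $d\geq3$, it follows that
\begin{equation}\label{e:gap}
\Theta_\mu(0)\leq\exp(-\Delta(\mu)^2/4d),\qquad\Delta(\mu)=\max_\xi|\hat\mu(\xi)|\,(1-|\hat\mu(\xi)|).
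\end{equation}

Call the empirical distribution of a vector or array its \emph{type}, and let $H$ denote entropy. There are at most $(n+1)^q$ types of vectors, and at most $\re^{nH(\mu)}$ vectors of type $\mu$. For each such vector, $v^\pi$ is uniform over the arrays of type $\mu$, whose number is at least $(dn+1)^{-q}\re^{dnH(\mu)}$. Every array $x$ of type $\mu$ satisfies $\prod_{i,a}\mu(x_{i,a})^{1-1/d}=\re^{-(d-1)nH(\mu)}$. Summing over the arrays that satisfy the constraints, we obtain for any set $T$ of rows
\begin{multline}\label{e:type}
\bE\#\{v\text{ of type }\mu:\ (Av)_i=b_i\text{ for }i\notin T,\ v^\pi_T=y\}\\
\leq(dn+1)^q\prod_{(i,a)\in T\times[d]}\mu(y_{i,a})^{1-1/d}\prod_{i\notin T}\Theta_\mu(b_i).
\end{multline}
Take $T=\emptyset$, $b=0$ and $q=p$. The expected number of null vectors is then at most $(dn+1)^{2p}$, and (i) follows from Markov's inequality.

For (ii), let $\delta=n^{-\eps/3}$. There are at most $(nq)^{2t_0}$ vectors $b$ with $|\supp b|\leq2t_0$. By \eqref{e:gap} and \eqref{e:type}, with overwhelming probability every $v$ with $|\supp Av|\leq2t_0$ has a type $\mu$ with $\Delta(\mu)\leq\delta$. Each $|\hat\mu(\xi)|$ is then at most $2\delta$ or at least $1-2\delta$. The function $(1-|\hat\mu(\xi)|^2)^{1/2}$ is subadditive in $\xi$, so the frequencies of the second kind form a subgroup.

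If this subgroup is nonzero, it contains $p^{k-1}\bZ_q$. By Parseval's identity, all but $4\delta n$ coordinates of $v$ are then congruent to a single residue $z$ modulo $p$. If $v$ is spread, then $z\neq0$. Hence $(Av)_i\equiv dz\not\equiv0\pmod p$ for all but $4d\delta n$ rows, a contradiction. So the subgroup is zero, and Fourier inversion gives $\max\mu\leq1/q+2\delta\leq2/q$.

For (iii), let $\cG$ be the event in (ii), and sum \eqref{e:type} over the types with $\max\mu\leq2/q$. The result is at most $(dn+1)^{2q}(2/q)^{(d-1)t}=n^{o(t)}q^{-(d-1)t}$, where $t=t_m$.
\end{proof}

\subsection{Second moment estimate}\label{s:second}

Let $q=p^k$. A vector $w\in\bZ_q^s$ is \emph{rich} if, for each $1\leq j\leq\min\{k,k_0\}$, its reduction modulo $p^j$ has at least $p^{js/2}$ distinct rearrangements. For $y\in\bZ_q^{[s]\times[d]}$ put
\[
\Psi(y)=q^{-s}\sum_{w\text{ rich}}\bE_\sigma\, e_q\Big(\sum_{i,a}w_i\,y_{\sigma(i,a)}\Big),
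\]
where $\sigma$ is a uniform permutation of $[s]\times[d]$. The function $\Psi$ is symmetric in the entries of $y$, and $|\Psi|\leq1$. The next estimate is the source of the exponent $d-1$.

\begin{proposition}\label{p:second}
Suppose that $q=p^k\leq s^{d-1-\eps}$, and let $r=p^j$ with $1\leq j\leq k$. Then
\[
\sum_{y\in\bZ_r^{[s]\times[d]}}|\Psi(p^{k-j}y)|\leq C^s\,r^{(d-1)s}\min\{r,q_0\}^{-\eps s/4}.
\]
\end{proposition}

\begin{proof}
Group the vectors $w$ by their reduction $u$ modulo $r$. This gives
\[
r^s\Psi(p^{k-j}y)=\sum_{u\in\bZ_r^s}\rho(u)\,\bE_\sigma\,e_r\Big(\sum_{i,a}u_i\,y_{\sigma(i,a)}\Big),
\]
where $0\leq\rho\leq1$. Moreover $\rho(u)=0$ unless the orbit $O$ of $u$ under rearrangements has size at least $L=\min\{r,q_0\}^{s/2}$.

Repeat each coordinate of $u$ exactly $d$ times and permute the resulting array at random. Do the same independently for $u'$. The two arrays can agree only if $u$ and $u'$ lie in the same orbit $O$. In that case they agree with probability at most $|O|^{-d}$, since the array has at least $|O|^d$ rearrangements. By orthogonality of characters, the mean of $|r^s\Psi(p^{k-j}y)|^2$ over $y$ is therefore at most
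\[
\sum_{|O|\geq L}|O|^{2-d}\leq L^{-\eps}\sum_O|O|^{-(d-2-\eps)}.
\]
The number of orbits with exactly $h$ distinct values is $\binom rh\binom{s-1}{h-1}\leq(r/s)^h(2\re)^s$. Each of them has size at least $s!/(s-h+1)!\geq(s/\re)^{h-1}$. Since $r\leq s^{d-1-\eps}$, the last sum is at most $C^s$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\subsection{Resampling estimate}\label{s:resample}

Let $q=p^k$ with $k\leq k_1$, let $t=t_m$, and let $t'$ be either $t_{m+1}$ or $0$. Take the rows $T=[t]$ and the columns $J=[t']$. Put $I=N(J)\setminus T$, and let $D$ be the union of all $(T,J)$-stopping sets of size less than $\gamma n$. Both $I$ and $D$ are determined by the edges at the rows outside $T$. Let $T^*$ be the set of rows of $T$ that are not adjacent to $D$, and put $s=|T^*|$.

Let $\cF$ be the $\sigma$-algebra generated by $T^*$ and the edges at the rows outside $T^*$. For $T_1\subset T$, the event $T^*=T_1$ says that every row of $T\setminus T_1$ is adjacent to $D$, and that all edges at $D$ end outside $T_1$. This event depends only on the edges at the rows outside $T_1$. Hence, given $\cF$, the points of $T^*$ are matched uniformly at random to the unused column points.

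Let $\cK$ be the set of vectors $v=p^{k-j}v'\in\bZ_q^n$ such that $1\leq j\leq k$, the vector $v'\in\bZ_{p^j}^n$ is spread, and $(Av)_i=0$ for all $i\notin I\cup T^*$.

\begin{proposition}\label{p:good}
Assume $\Fl(p^j,t)$ for all $j\leq\max\{k-1,k_0\}$. Then the following hold with overwhelming probability.
\begin{enumerate}
\item[(a)] $|D|\leq n^{1-2\eps}$ and $|I|\geq dt'-n^{1-3\eps/2}$.
\item[(b)] $\sum_{v\in\cK}|\Psi(v^\pi_{T^*})|\leq1$.
\item[(c)] Every spread $w\in\bZ_q^n$ with $|\supp A^tw|\leq2t'$ has a rich restriction to $T^*$.
\end{enumerate}
The events (a) and (b) are $\cF$-measurable.
\end{proposition}

\begin{proof}
Measurability of (b) follows from the symmetry of $\Psi$. The bound on $|D|$ is Proposition \ref{p:rel}. Each edge at $J$ fails to reach a new row outside $T$ with conditional probability $O(t/n)$, so the bound on $|I|$ follows from Chernoff's inequality. On (a) we have $s=t-o(t)$. Since $(1-\eps)(d-1-\eps)>d-1-d\eps$, we also have $q\leq s^{d-1-\eps}$.

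We turn to (b). Consider two vectors counted by $N_{p^k}(b,y)$ that agree modulo $p^{k-1}$. Their difference is $p^{k-1}$ times a null vector of $A$ over $\bF_p$. By Proposition \ref{p:small}(i) and the hypothesis, there is thus an event $\cG$ of overwhelming probability, contained in (a), such that
\[
\bE[\one_\cG N_{p^j}(b,y)]\leq n^{o(t)}\Lambda_j\,p^{-j(d-1)t}\qquad(1\leq j\leq k,\ |\supp b|\leq t).
\]
Here $\Lambda_j=p^{(d-1)t}$ if $j=k>k_0$, and $\Lambda_j=1$ otherwise.

If $p^{k-j}v'\in\cK$, then $v'$ is counted by $N_{p^j}(b,y)$ for $y=(v')^\pi_T$ and some $b$ with $|\supp b|\leq dt'$. There are $n^{o(t)}$ such $b$, at most $2^t$ possible sets $T^*$, and $n^{o(t)}$ choices for the entries of $y$ outside $T^*\times[d]$. Summing over the remaining entries of $y$ with Proposition \ref{p:second}, we get
\[
\bE\Big[\one_\cG\sum_{v\in\cK}|\Psi(v^\pi_{T^*})|\Big]\leq n^{o(t)}\sum_{j=1}^k\Lambda_j\min\{p^j,q_0\}^{-\eps t/4}\leq n^{o(t)}p^{-\eps t/4}.
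\]
The last step uses $k_0\eps/4\geq d$. As $p\geq n^\alpha/2$, Markov's inequality gives (b).

For (c), fix $r=p^j$ with $j\leq\min\{k,k_0\}$, and a set $T_1\subset T$ of size $s_1\geq t/2$. Work on the events of Proposition \ref{p:small}(i) and (ii) for $A^t$. Each right-hand side then has at most $\exp(jn^\eps)$ preimages under $A^t$ modulo $r$. So there are $n^{o(t)}$ spread vectors $w\in\bZ_r^n$ with $|\supp A^tw|\leq2t'$, and each takes every value at most $2n/r$ times.

These events and the law of $A$ are invariant under row permutations. We may therefore replace $T_1$ by a uniformly random sequence of $s_1$ distinct rows, independent of $A$. The restriction of a given $w$ then equals a given vector with probability at most $(3/r)^{s_1}$. At most $(s_1+1)^rr^{s_1/2}$ vectors have fewer than $r^{s_1/2}$ rearrangements. A union bound over $w$, $j$ and $T_1$ shows that (c) fails on (a) and these events with probability at most $n^{o(t)}p^{-t/4}$.
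\end{proof}

We now count left null vectors in terms of right null vectors.

\begin{proposition}\label{p:count}
Let $b\in\bZ_q^n$, and let $z\in\bZ_q^I$ be $\cF$-measurable. Let $D'=D$ if $t'>0$, and $D'=\emptyset$ if $t'=0$. Let $X$ be the number of $w\in\bZ_q^n$ such that $w|_{T^*}$ is rich, $w|_I=z$, and $(A^tw)_j=b_j$ for all $j\notin J\cup D'$. Then
\[
\bE[X\mid\cF]\leq2q^{|J|+|D'|-|I|}
\]
on the event (b), provided in the case $t'=0$ that
\begin{enumerate}
\item[(d)] no nonzero null vector of $A$ over $\bF_p$ is supported in $D$.
\end{enumerate}
The event (d) is $\cF$-measurable.
\end{proposition}

\begin{proof}
All edges at $D$ end outside $T^*$, so (d) is $\cF$-measurable. By orthogonality,
\[
\bE[X\mid\cF]=q^{|J|+|D'|-n}\sum_{v:\ v|_{J\cup D'}=0}e_q(-b\cdot v)\sum_{w:\ w|_I=z,\ w|_{T^*}\text{ rich}}\bE[e_q(w\cdot Av)\mid\cF].
\]
For $i\notin I\cup T^*$, the sum over $w_i$ gives $q\one((Av)_i=0)$. The coordinates in $I$ give a factor of modulus one. The sum over $w|_{T^*}$ gives $q^s\Psi(v^\pi_{T^*})$. Hence
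\[
\bE[X\mid\cF]\leq q^{|J|+|D'|-|I|}\sum_v|\Psi(v^\pi_{T^*})|,
\]
where $v$ vanishes on $J\cup D'$ and $(Av)_i=0$ for $i\notin I\cup T^*$. The term $v=0$ is at most $1$. It remains to check that every other $v$ lies in $\cK$.

Write $v=p^{k-j}v'$ with $v'\in\bZ_{p^j}^n$ nonzero modulo $p$. The support $S$ of $v'$ modulo $p$ is $(T,J)$-stopping. If $v'$ is not spread, then $S\subset D$. For $t'>0$ this is impossible, because $v'$ vanishes on $D$. For $t'=0$ we have $I=\emptyset$, and no row of $T^*$ is adjacent to $S$. Then $Av'\equiv0\pmod p$, contrary to (d).
\end{proof}

\subsection{Induction on the modulus}\label{s:induct}

\begin{proposition}\label{p:flat}
$\Fl(p^k,t_m)$ holds for all $1\leq k\leq k_1$ and $m\geq k$.
\end{proposition}

\begin{proof}
For $k\leq k_0$ this is Proposition \ref{p:small}(iii). Let $k>k_0$ and $m\geq k$, and use Section \ref{s:resample} with $q=p^k$, $t=t_{m-1}$ and $t'=t_m$. By induction the hypothesis of Proposition \ref{p:good} holds. Let $\cG$ be the intersection of (a), (b) and (c).

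We verify $\Fl(q,t')$ for $A^t$. Fix $b$ with $|\supp b|\leq t'$, and $y\in\bZ_q^{J\times[d]}$. We must count the spread $w$ such that $(A^tw)_j=b_j$ for $j\notin J$, and such that the values of $w$ at the rows matched to $J\times[d]$ are given by $y$. The last condition forces $w|_I=z$ for an $\cF$-measurable $z$. Also $|\supp A^tw|\leq2t'$, so $w|_{T^*}$ is rich on $\cG$. On $\cG$ the number of such $w$ is therefore at most the quantity $X$ of Proposition \ref{p:count}. On (a) and (b),
\[
\bE[X\mid\cF]\leq2q^{t'+|D|-|I|}=n^{o(t')}q^{-(d-1)t'}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{e:dir}]
It suffices to prove the statement for $A^t$. Use Section \ref{s:resample} with $q=p^{k_1}$, $t=t_{k_1}$, $t'=0$ and $b=0$. By Proposition \ref{p:flat}, the events (a), (b) and (c) have overwhelming probability. Apply Proposition \ref{p:sparse} to $A$ and to $A^t$. Outside an event of probability $O(n^{1-d})$, if $A$ has no twins, then (a)--(d) hold and every nonzero null vector of $A^t$ over $\bF_p$ is spread.

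Suppose in addition that $A^tw\equiv0\pmod q$ for some $w\not\equiv0\pmod p$. The multiples of $w$ by the units of $\bZ_q$ are distinct and spread, so by (c) they are all counted by $X$. Thus $X\geq q/2$. By Proposition \ref{p:count} and Markov's inequality, the probability that (b) and (d) hold and $X\geq q/2$ is at most $4/q$. As $q\leq n^{d-1}$, this proves \eqref{e:dir}.
\end{proof}

\section{Proof of Theorem \ref{t:mod} for Undirected Graphs}

Fix $0<\eps<1/10$, and put $\beta=d-\eps$, $\eta=\eps/20$ and $\kappa=\eta/4$. For an odd prime $p$ we consider the following groups $G$ of order $p^2$, each with a nondegenerate symmetric bicharacter $\chi$:
\begin{enumerate}
\item $G=\bZ_{p^2}$ and $\chi(x,y)=e_{p^2}(2\ell xy)$, where $1\leq\ell\leq p-1$;
\item $G=\bF_p^2$ and $\chi((w,v),(w',v'))=e_p(wv'+w'v)$.
\end{enumerate}
A subgroup $H$ is \emph{isotropic} if $\chi=1$ on $H\times H$. The isotropic subgroups of order $p$ are $p\bZ_{p^2}$ in the first case and the two coordinate axes in the second. For $u\in G^n$ put
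\[
\phi(u)=\bE\prod_{\text{edges }\{i,j\}}\chi(u_i,u_j).
\]
In the first case $\phi(u)=\bE e_{p^2}(\ell u^tAu)$. In the second case $\phi(w,v)=\bE e_p(v^tAw)$. For $a:G\to\bC$ we write $\hat a(x)=\sum_ya(y)\chi(x,y)$, and all norms of functions on $G$ refer to counting measure.

We divide the vectors $u$ into two classes according to the size of $\phi(u)$. Section \ref{s:frac} handles those for which it is small, and Section \ref{s:inv} those for which it is large. The main term is bounded in Section \ref{s:mainterm}, and we conclude in Section \ref{s:end}.

\subsection{Fractional moment estimate}\label{s:frac}

We begin with a hafnian analogue of the known bounds for permanents in terms of singular values; see \cite{BD} and the references there.

\begin{proposition}\label{p:haf}
Let $K$ be a complex symmetric $n\times n$ matrix with operator norm at most $\lambda n$ and Hilbert--Schmidt norm at most $Bn$. Then
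\[
\Big|\bE\prod_{\text{edges }\{i,j\}}K_{ij}\Big|\leq\lambda^{dn/2}\exp\big(C(1+B/\lambda)\sqrt n\log n\big).
\]
\end{proposition}

\begin{proof}
Use the Takagi factorization $K=nU\operatorname{diag}(\sigma_i)U^t$, where $U$ is unitary and $0\leq\sigma_i\leq\lambda$. Note that $\sum_i\sigma_i\leq B\sqrt n$. Let $\xi$ be a standard real Gaussian vector, and put $z=U\operatorname{diag}(\sqrt{n\sigma_i})\xi$, so that $\bE z_iz_j=K_{ij}$. Let $h=dn/2$. By Wick's formula, the expectation to be bounded equals $\bE\prod_jz_j^d/(2h-1)!!$.

By the AM--GM inequality, $\prod_j|z_j|^d\leq Z^h$, where $Z=\sum_i\sigma_i\xi_i^2$. For $x=\lambda(1+1/n)$,
\[
\bE Z^h\leq h!\,(2x)^h\,\bE\re^{Z/2x}=h!\,(2x)^h\prod_i(1-\sigma_i/x)^{-1/2}.
\]
Finally, $h!\,2^h/(2h-1)!!\leq2h+1$ and $-\log(1-\sigma_i/x)\leq(\sigma_i/\lambda)\log(n+1)$.
\end{proof}

\begin{proposition}\label{p:frac}
If $p^2\leq n^{(1-\eps)\beta/2}$, then
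\[
\sum_{u\in G^n}|\phi(u)|^{\beta/d}\leq p^n\exp(n^{1-\eta/2}).
\]
\end{proposition}

The proof replaces the empirical measure of $u$ by a model taken from a small family. This is in the spirit of the transference principle \cite{GT} and its proof by boosting \cite{TTV}. We use Maurey's sampling method \cite{Pis} at many scales, as in work on the restricted isometry property \cite{HR}.

\begin{proof}
Put $\delta=n^{-\eta}$ and $M=(p/\delta)^{2/\beta}$. The hypothesis gives $M^2\leq\delta^{18}n$. To a probability measure $\nu$ on $G$ attach the weight
\[
\omega(x)=(p\nu(x)+\delta/p)^{-2/\beta}\leq M.
\]
Fix $u\in G^n$, and let $\mu$ be its empirical measure.

\emph{Step 1: the model.} A \emph{test of size $m\geq1$} for $\nu$ is a set of the form
\[
E=\Big\{x\in G:\ \omega(x)\Big|\sum_{i=1}^m\zeta_i\chi(x,y_i)\Big|^2\geq\theta\Big\},\qquad\zeta_i\in\{0,\pm1,\pm\mathrm i\},\quad y_i\in G,\quad\theta\in\bR.
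\]
For a given $\nu$ there are at most $(5p^2)^m(p^2+1)\leq p^{8m}$ such sets. Start with the uniform measure $\nu$. As long as some test $E$ of some size $m$ violates
\begin{equation}\label{e:test}
\mu(E)\leq(1+\delta)\nu(E)+\frac m{\delta^2n},
\end{equation}
replace $\nu$ by $(1+\delta\one_E)\nu/(1+\delta\nu(E))$. This increases $\sum_j\log\nu(u_j)$ by at least
\[
n\delta\Big(\frac{\mu(E)}{1+\delta}-\nu(E)\Big)\geq\frac m{2\delta}.
\]
That sum starts at $-2n\log p$ and is never positive. So the sizes of the tests used add up to at most $4\delta n\log p$. The process therefore stops, at a measure $\nu$ that satisfies \eqref{e:test} for all its tests. This $\nu$ belongs to a family of $\exp(O(\delta n\log^2n))$ measures that does not depend on $u$.

\emph{Step 2: comparison of $\mu$ with $\nu$.} We claim that every $a:G\to\bC$ satisfies
\begin{equation}\label{e:compare}
\sum_x\mu(x)\omega(x)|\hat a(x)|^2\leq(1+O(\delta))\,p^{-2/\beta}\|\hat a\|_\beta^2+\delta\|a\|_1^2/M.
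\end{equation}
We may assume that $\|a\|_1=1$. Put $g=\sqrt\omega\,|\hat a|\leq\sqrt M$. The function $a/2$ is a convex combination of the functions $\zeta\one_{\{y\}}$ with $\zeta\in\{0,\pm1,\pm\mathrm i\}$. Sample $m$ terms of this combination independently. By Hoeffding's inequality and a union bound over $G$, some function $(2/m)\sum_{i\leq m}\zeta_i\chi(\cdot,y_i)$ is uniformly within $C\sqrt{\log n/m}$ of $\hat a$.

For $0<\tau\leq\sqrt M$ it follows that there is a test of size $O(M\log n/(\delta\tau)^2)$ that contains $\{g\geq\tau\}$ and is contained in $\{g\geq(1-2\delta)\tau\}$. By \eqref{e:test},
\[
\mu(g\geq\tau)\leq(1+\delta)\,\nu(g\geq(1-2\delta)\tau)+O\Big(\frac{M\log n}{\delta^4\tau^2n}\Big).
\]
Integrate against $2\tau\,\mathrm d\tau$ over $[\sqrt{M/n},\sqrt M]$, and bound the contribution of smaller $\tau$ by $M/n$. This gives
\[
\sum_x\mu(x)g(x)^2\leq(1+O(\delta))\sum_x\nu(x)g(x)^2+O\Big(\frac{M\log^2n}{\delta^4n}\Big).
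\]
The last term is at most $\delta/M$. Since $\nu\omega\leq p^{-2/\beta}\nu^{1-2/\beta}$, H\"older's inequality gives $\sum_x\nu(x)g(x)^2\leq p^{-2/\beta}\|\hat a\|_\beta^2$. This proves \eqref{e:compare}.

\emph{Step 3: the operator norm.} Let $1/\beta+1/\beta'=1$, and let $\|b\|_{\beta'}=1$. The Hausdorff--Young inequality gives $\|\hat b\|_\beta\leq p^{2/\beta}$, and H\"older's inequality gives $\|b\|_1\leq p^{2/\beta}\leq M$. So \eqref{e:compare} yields
\begin{equation}\label{e:dual}
\sum_x\mu(x)\omega(x)|\hat b(x)|^2\leq(1+O(\delta))\,p^{2/\beta}.
\end{equation}
Put $K_{ij}=\sqrt{\omega(u_i)\omega(u_j)}\,\chi(u_i,u_j)$. Given $f\in\bC^n$ with $\sum_j|f_j|^2=n$, let
\[
a=\frac1n\sum_jf_j\sqrt{\omega(u_j)}\,\one_{\{u_j\}}.
\]
Then $\|a\|_1^2\leq M$ and $(Kf)_i=n\sqrt{\omega(u_i)}\,\hat a(u_i)$. By the Cauchy--Schwarz inequality and \eqref{e:dual},
\[
\Big|\sum_xb(x)\hat a(x)\Big|^2=\Big|\frac1n\sum_jf_j\sqrt{\omega(u_j)}\,\hat b(u_j)\Big|^2\leq(1+O(\delta))\,p^{2/\beta}.
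\]
Taking the supremum over $b$, we get $\|\hat a\|_\beta^2\leq(1+O(\delta))p^{2/\beta}$. Now \eqref{e:compare}, applied to $a$, shows that $\|K\|\leq(1+O(\delta))n$.

The Hilbert--Schmidt norm of $K$ is at most $Mn$, and $M\sqrt n\log n\leq\delta n$. Also $\bE\prod K_{ij}=\phi(u)\prod_j\omega(u_j)^{d/2}$. Proposition \ref{p:haf} therefore gives
\[
|\phi(u)|^{\beta/d}\leq\re^{O(\delta n)}\prod_{j=1}^n\big(p\nu(u_j)+\delta/p\big).
\]
For a fixed $\nu$, the product sums to $p^n(1+\delta)^n$ over $u\in G^n$. Summing over the family from Step 1 completes the proof.
\end{proof}

For the rest of the section, $p$ is a prime between $n^{(1-2\eps)\beta/4}/2$ and $n^{(1-2\eps)\beta/4}$. Then $n^{d/2-2d\eps}\leq p^2\leq n^{d/2}$, and it suffices to prove \eqref{e:und} for this $p$.

\subsection{Inverse estimate}\label{s:inv}

Call $u\in G^n$ \emph{degenerate} if all but at most $n^{1-\kappa/3}$ of its coordinates lie in one coset of an isotropic subgroup of order $p$.

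\begin{proposition}\label{p:inv}
There are at most $\re^{o(n)}(p/2)^n$ nondegenerate $u\in G^n$ with $|\phi(u)|\geq\exp(-n^{1-\kappa})$.
\end{proposition}

\begin{proof}
Let $|\phi(u)|\geq\exp(-n^{1-\kappa})$, and put $\theta=n^{-\kappa/2}$ and $K_{ij}=\chi(u_i,u_j)$. Proposition \ref{p:haf}, with $B=1$ and $\lambda=\max\{\|K\|/n,1/2\}$, gives $\|K\|\geq(1-O(\theta^2))n$. Let $\rho$ be the law of $u_i-u_j$ for independent uniform indices $i,j$. Then $0\leq\hat\rho\leq1$, and
\[
\sum_x\rho(x)\hat\rho(x)=n^{-4}\Tr\big((KK^*)^2\big)\geq1-O(\theta^2).
\]
By sampling from $\rho$, there are $m=\lceil n^{2\kappa}\rceil$ points $y_i$ such that $\tilde\rho=m^{-1}\sum_i\operatorname{Re}\chi(\cdot,y_i)$ is uniformly within $\theta$ of $\hat\rho$. Put $\Gamma=\{\tilde\rho\geq1-2\theta\}$. There are only $\re^{o(n)}$ possibilities for $\Gamma$. We have $0\in\Gamma$ and $\rho(\Gamma)\geq1-O(\theta)$.

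Let $\Gamma_1$ be the sumset of $20$ copies of $\Gamma$. Since $(1-\hat\rho)^{1/2}$ is subadditive, $\hat\rho\geq1-O(\theta)$ on $\Gamma_1$. For nonempty $Y\subset\Gamma_1$ put
\[
Y^*=\Big\{y\in G:\ \frac1{|Y|}\sum_{x\in Y}\operatorname{Re}\chi(x,y)\geq\frac12\Big\}.
\]
Markov's inequality gives $\rho(Y^*)\geq1-O(\theta)$, and Parseval's identity gives $|Y^*|\leq4p^2/|Y|$.

We now find a set $W$, determined by $\Gamma$, such that $\rho(W)\geq1-O(\theta)$ and either $|W|\leq p/2$ or $W$ is an isotropic subgroup of order $p$. If $|\Gamma|\leq p/2$, take $W=\Gamma$. If $|\Gamma_1|\geq8p$, take $W=\Gamma_1^*$. Otherwise let $H$ be the stabilizer of $\Gamma_1$. Kneser's theorem \cite{TV} states that $|\Gamma_1|\geq20|\Gamma|-19|H|$. Hence $H\neq\{0\}$, and so $|H|=p$. We have $H\subset\Gamma_1$, and $H^*$ is the annihilator of $H$, a subgroup of order $p$. If $H^*=H$, take $W=H$. If not, then $H^*$ meets each coset of $H$ once, and we take $W=H^*\cap\Gamma_1$, which has fewer than $8$ elements.

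For some $i$, all but $O(\theta n)$ coordinates of $u$ lie in $u_i+W$. If $u$ is nondegenerate, it follows that $|W|\leq p/2$. There are $\re^{o(n)}$ choices for $\Gamma$, for $u_i$, and for the positions and values of the exceptional coordinates. There are at most $(p/2)^n$ choices for the other coordinates.
\end{proof}

\subsection{Sparse vector estimate}\label{s:mainterm}

Proposition \ref{p:sparse} bounds the probability that a sparse null vector exists. We also need to bound the expected number of such vectors.

\begin{proposition}\label{p:mainterm}
The expected number of $v\in\bF_p^n$ with $Av=0$ and $|\supp v|\leq n^{1-\kappa/3}$ is $O(1)$.
\end{proposition}

\begin{proof}
The \emph{pattern} of a nonzero null vector consists of its support $S$, its values on $S$, and the pairs of points that involve $S$, together with the vertices these pairs touch. The equation $Av=0$ depends only on the pattern, and it holds separately for each connected component of the pattern. Say that a pattern has type $\tau=(s,x,h)$ if $|S|=s$ and it has $x$ vertices and $h$ edges. Each of its vertices outside $S$ has at least two edges, so
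\[
h-x\geq(d/2-1)s,\qquad x\leq h\leq ds.
\]
Let $x!\,y_\tau$ be the number of connected patterns of type $\tau$ on the vertex set $[x]$. This number does not depend on $n$. The expected number of null vectors whose pattern has $L$ components is
\begin{equation}\label{e:pattern}
\frac1{L!}\sum_{\tau_1,\dots,\tau_L}\frac{n(n-1)\cdots(n-\sum_ix_i+1)}{(dn-1)(dn-3)\cdots(dn-2\sum_ih_i+1)}\prod_{i=1}^Ly_{\tau_i},
\end{equation}
where the sum is over $\sum_ix_i\leq n$. The expectation in the proposition is therefore at most $\exp(\sum_\tau y_\tau n^{x-h})$, where $\tau$ runs over the types with $s\leq n^{1-\kappa/3}$.

To bound $y_\tau$ we use a smaller graph. Let $m=n^{1-\kappa/4}+O(1)$ be even. Then $p^2\leq m^{(1-\eps)\beta/2}$, so Proposition \ref{p:frac} applies to the model on $m$ vertices. Taking $G=\bF_p^2$, we see that its expected number of null vectors is $p^{-m}\sum_u\phi(u)\leq\re^m$. In \eqref{e:pattern}, with $m$ in place of $n$, keep only the term with $L=\lfloor m/x\rfloor$ components, all of type $\tau$. This gives
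\[
\frac1{L!}\big(C^{-s}y_\tau m^{x-h}\big)^L\leq\re^m .
\]
Since $m/L\leq2ds$, we conclude that $y_\tau m^{x-h}\leq C^sm$. Hence
\[
y_\tau n^{x-h}\leq C^sn\,(m/n)^{s/2}\leq n\,(Cn^{-\kappa/8})^s.
\]
The types with $s\geq16/\kappa$ thus contribute $o(1)$.

For smaller $s$ there are only boundedly many underlying multigraphs. For each of them, the linear system for the values on $S$ has no zero column and has at most $d$ nonzero entries in each row. Its rank is therefore at least $s/d$. So $y_\tau=O(p^{s-s/d})$. As $p\leq n^{d/4}$, we get $y_\tau n^{x-h}=O(n^{(3-d)s/4})=O(1)$.
\end{proof}

\subsection{Completion of the proof}\label{s:end}

\begin{proof}[Proof of \eqref{e:und}]
Split the nondegenerate $u$ according to whether $|\phi(u)|<\exp(-n^{1-\kappa})$. Propositions \ref{p:frac} and \ref{p:inv} give, for each of our pairs $(G,\chi)$,
\begin{equation}\label{e:nondeg}
p^{-n}\sum_{u\text{ nondegenerate}}|\phi(u)|\leq\exp\big(n^{1-\eta/2}-(1-\beta/d)n^{1-\kappa}\big)+\re^{o(n)}2^{-n}\leq\frac1p.
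\end{equation}
Let $\cC$ be the set of vectors in $\bF_p^n$ that are constant apart from at most $n^{1-\kappa/3}$ coordinates. Then $|\cC|=\re^{o(n)}$. If a null vector lies in $\cC$, then its constant value is zero, because $p\nmid d$ and some vertex has no exceptional neighbor.

If $Aw\equiv0\pmod p$, then by the symmetry of $A$ the value of $w^tAw$ modulo $p^2$ depends only on $w$ modulo $p$. It is a multiple of $p$. Let $X$ be the number of null vectors $w\in\bF_p^n\setminus\cC$ for which this value is zero. Then
\[
X=\frac1p\sum_{\ell=0}^{p-1}X_\ell,\qquad X_\ell=\sum_{w\notin\cC,\ Aw=0}e_{p^2}(\ell w^tAw).
\]
Let $\ell\neq0$. Writing $u=w+pv$ and summing over $v$ shows that
\[
X_\ell=p^{-n}\sum_{u\in\bZ_{p^2}^n:\ (u\bmod p)\notin\cC}e_{p^2}(\ell u^tAu).
\]
The sum runs exactly over the nondegenerate $u$, so $|\bE X_\ell|\leq1/p$ by \eqref{e:nondeg}. For $\ell=0$ we have
\begin{align*}
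X_0&=p^{-n}\sum_{w\notin\cC}\ \sum_{v\in\bF_p^n}e_p(v^tAw)\\
&=\#\{v\in\cC:Av=0\}-p^{-n}\sum_{v,w\in\cC}e_p(v^tAw)+p^{-n}\sum_{v,w\notin\cC}e_p(v^tAw).
\end{align*}
The first term has expectation $O(1)$ by Proposition \ref{p:mainterm}. The second is $o(1)$, since $|\cC|=\re^{o(n)}$. The expectation of the third is bounded by \eqref{e:nondeg} with $G=\bF_p^2$. Altogether, $\bE X=O(1/p)$.

Suppose that the event in \eqref{e:und} occurs, with the vector $v$. By Proposition \ref{p:sparse}, outside an event of probability $O(n^{1-d})$ we have $v\notin\cC$. All $p-1$ nonzero multiples of $v$ are then counted by $X$. By Markov's inequality, the probability in \eqref{e:und} is at most $O(n^{1-d})+\bE X/(p-1)=O(1/p^2)$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BD} R.~Berkowitz and P.~Devlin. A stability result using the matrix norm to bound the permanent. arXiv:1606.07474.
\bibitem{Bol} B.~Bollob\'as. A probabilistic proof of an asymptotic formula for the number of labelled regular graphs. \emph{European J. Combin.} 1 (1980).
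\bibitem{CJMS} M.~Campos, M.~Jenssen, M.~Michelen and J.~Sahasrabudhe. The singularity probability of a random symmetric matrix is exponentially small. \emph{J. Amer. Math. Soc.} 38 (2025).
\bibitem{Cook} N.~Cook. On the singularity of adjacency matrices for random regular digraphs. \emph{Probab. Theory Related Fields} 167 (2017).
\bibitem{CTV} K.~Costello, T.~Tao and V.~Vu. Random symmetric matrices are almost surely nonsingular. \emph{Duke Math. J.} 135 (2006).
\bibitem{GT} B.~Green and T.~Tao. The primes contain arbitrarily long arithmetic progressions. \emph{Ann. of Math.} 167 (2008).
\bibitem{HR} I.~Haviv and O.~Regev. The restricted isometry property of subsampled Fourier matrices. \emph{Proc. SODA} (2016).
\bibitem{HH} Y.~He and J.~Huang. The oriented Kesten--McKay law for random regular digraphs. arXiv:2609.05297.
\bibitem{HSW} X.~Hu, Z.~Song and X.~Wu. Sharp singularity asymptotics for discrete random matrices. arXiv:2609.39463.
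\bibitem{Huang} J.~Huang. Invertibility of adjacency matrices for random $d$-regular graphs. \emph{Duke Math. J.} 170 (2021). arXiv:1807.06465.
\bibitem{JSS} V.~Jain, A.~Sah and M.~Sawhney. The smallest singular value of dense random regular digraphs. \emph{Int. Math. Res. Not.} (2022).
\bibitem{KKS} J.~Kahn, J.~Koml\'os and E.~Szemer\'edi. On the probability that a random $\pm1$-matrix is singular. \emph{J. Amer. Math. Soc.} 8 (1995).
\bibitem{Kom} J.~Koml\'os. On the determinant of $(0,1)$ matrices. \emph{Studia Sci. Math. Hungar.} 2 (1967).
\bibitem{LLTTY} A.~Litvak, A.~Lytova, K.~Tikhomirov, N.~Tomczak-Jaegermann and P.~Youssef. Adjacency matrices of random digraphs: singularity and anti-concentration. \emph{J. Math. Anal. Appl.} 445 (2017).
\bibitem{Mes} A.~M\'esz\'aros. The distribution of sandpile groups of random regular graphs. \emph{Trans. Amer. Math. Soc.} 373 (2020).
\bibitem{NP} H.~H.~Nguyen and A.~Pan. A note on the singularity probability of random directed $d$-regular graphs. arXiv:2308.06461.
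\bibitem{NW} H.~H.~Nguyen and M.~M.~Wood. Cokernels of adjacency matrices of random $r$-regular directed graphs. Preprint, 2018.
\bibitem{OAI} OpenAI. The sharp exponential rate of singularity for symmetric Bernoulli matrices. Preprint, 2026, \texttt{github.com/openai/math}.
\bibitem{Pis} G.~Pisier. Remarques sur un r\'esultat non publi\'e de B.~Maurey. \emph{S\'eminaire d'Analyse Fonctionnelle} (1980--1981).
\bibitem{SWYY} Z.~Song, H.~Wang, S.~Yin and K.~Yu. The singularity probability of dense random regular graphs. arXiv:2610.09380.
\bibitem{TV} T.~Tao and V.~Vu. \emph{Additive Combinatorics}. Cambridge University Press, 2006.
\bibitem{Tik} K.~Tikhomirov. Singularity of random Bernoulli matrices. \emph{Ann. of Math.} 191 (2020).
\bibitem{TTV} L.~Trevisan, M.~Tulsiani and S.~Vadhan. Regularity, boosting, and efficiently simulating every high-entropy distribution. \emph{Proc. CCC} (2009).
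\bibitem{Wor} N.~Wormald. Models of random regular graphs. In \emph{Surveys in Combinatorics}, Cambridge University Press, 1999.
\end{thebibliography}

\end{document}
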